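# Weighted analytic regularity for the integral fractional Laplacian in subanalytic domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weighted analytic regularity for the Dirichlet problem for $(-\Delta)^s$, $0<s\le 1$, with analytic right-hand side in bounded subanalytic domains of $\mathbb R^d$. The boundary may have cusps, tangential intersections and arbitrary analytic singularities. Every such domain splits into finitely many curved cubes on which the solution obeys the same type of estimates as on the unit cube. As a consequence, a conforming $hp$ finite element method with $N$ unknowns converges at the rate $\exp(-bN^{1/(2d)})$. The proof constructs a bi-Lipschitz action of the group $\mathbb R^d$ that preserves the domain, has finitely many orbits, and is holomorphic in the group parameter.

## 1. Introduction

We consider the Dirichlet problem

$$(-\Delta)^s u=f\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^d\setminus\Omega, \tag{1.1}$$

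where $0<s\le1$, the set $\Omega\subset\mathbb R^d$ is bounded and open, and $f$ is analytic on $\overline\Omega$. We ask for which $\Omega$ the solution has the weighted analytic regularity that underlies exponentially accurate approximation. We show that it suffices for $\Omega$ to be piecewise analytic in the widest usual sense, namely subanalytic. Nothing is assumed about how the pieces of the boundary meet.

For $s=1$, weighted analytic regularity was established in polygons by Babuška and Guo [BG88] and in polyhedra by Costabel, Dauge and Nicaise [CDN12]. For $s<1$ the solution is singular along the whole boundary [RS14, Gru15], and in general Lipschitz domains only finite regularity is available [BoN23]. Faustmann, Marcati, Melenk and Schwab obtained analytic estimates with vertex and edge weights in polygons [FMMS22]. That paper is our starting point. The same authors later treated polyhedra in $\mathbb R^3$ [FMMS23b].

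These analytic results rest on a finite list of conical model neighborhoods, which are analyzed by scaling. General piecewise analytic geometry has no such list. The region between two tangent spheres, a blending surface that pinches to a point, and a solid bounded by a Whitney umbrella are described by polynomial inequalities, yet they are not locally diffeomorphic to polyhedra. In this generality our results are, to our knowledge, new also for the Laplacian.

We use neither the Caffarelli–Silvestre extension nor a classification of singularities. If bi-Lipschitz maps $\Phi_z$ preserve $\Omega$ and depend holomorphically on $z$, then so does $u\circ\Phi_z$. This idea is known from Hunziker's distortion analyticity [Hun86], Angenent's parameter trick [Ang90], and shape holomorphy of singular integrals [HS21]. The difficulty is to find enough such maps.

Lipschitz stratifications [Mos85, Par94] provide Lipschitz vector fields tangent to the boundary, but their flows need not be analytic in time. The trivializations of [PP17] are analytic in the parameter, but that construction does not give Lipschitz bounds. The complex cells of [BiN19] give holomorphic charts rather than deformations of the ambient space. Theorem 4.1 achieves both properties at once. It builds on Valette's decomposition of space into bands between Lipschitz graphs, and on his method of lifting maps through these bands [Val05]. The new ingredient is holomorphic control of subanalytic functions along the lifted maps.

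### 1.1. Impact on numerical methods

For $s=1$, exponential convergence of $hp$ methods is known in polygons and polyhedra; see [SS18] and its references. For $s<1$, the rate $\exp(-bN^{1/4})$ in polygons is proved in [FMMS23a]. Root-exponential convergence on the three-dimensional cube is proved in [BFMMS26], which also points to work on general polyhedra. Theorem 2.2 gives the rate $\exp(-bN^{1/(2d)})$ in every dimension and for every subanalytic domain. This covers all solids bounded by finitely many trimmed rational spline surfaces, since such solids are semialgebraic.

### 1.2. Structure of this text

Section 2 contains the setting and the main results. Section 3 prepares two tools from subanalytic geometry. Section 4 constructs the deformations, and Section 5 derives the regularity theorem from them. Section 6 treats $hp$ approximation, using decay estimates proved in Appendix A. Section 7 concludes.

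### 1.3. Notation

We write $P_\rho$ for the polydisc of radius $\rho$ about $0$ in $\mathbb C^n$. A function of a real variable $z$ *extends to* $P_\rho$ if it agrees on $P_\rho\cap\mathbb R^n$ with a holomorphic function on $P_\rho$. The symbol $\operatorname{Lip}$ denotes the Lipschitz constant, and $A\sim B$ means $cB\le A\le CB$. The positive constants $b,c,C$ may change from line to line. They never depend on points, orders of differentiation or discretization parameters.

## 2. Setting

For $s<1$, let $\widetilde H^s(\Omega)$ consist of the functions in $H^s(\mathbb R^d)$ that vanish a.e. outside $\Omega$, and let

$$a(u,v)=\frac{C(d,s)}2\iint_{\mathbb R^d\times\mathbb R^d}\frac{(u(x)-u(y))(v(x)-v(y))}{|x-y|^{d+2s}}\,dx\,dy$$

with the usual normalizing constant. For $s=1$, let $\widetilde H^1(\Omega)=H^1_0(\Omega)$ and $a(u,v)=\int\nabla u\cdot\nabla v$. In both cases $a(v,v)^{1/2}$ is equivalent to the $H^s(\mathbb R^d)$ norm on $\widetilde H^s(\Omega)$. The solution of (1.1) is the $u\in\widetilde H^s(\Omega)$ with $a(u,v)=\int_\Omega fv$ for all $v\in\widetilde H^s(\Omega)$. We normalize the data by assuming that, for some $\rho_f>0$,

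$$f\text{ is holomorphic and }|f|\le1\text{ on }\{w\in\mathbb C^d:\operatorname{dist}(w,\Omega)<\rho_f\}. \tag{2.1}$$

### 2.1. Subanalytic sets

A bounded set is subanalytic if, near each point of $\mathbb R^d$, it is a projection of a bounded set described by finitely many analytic equations and inequalities. For unbounded sets and for graphs of functions, "subanalytic" will mean globally subanalytic, that is, definable in $\mathbb R_{\rm an}$. Semialgebraic sets are examples. We use the following standard facts [DM96, YC04].

- **(S1)** The class is stable under Boolean operations and projections, hence under taking closures, distance functions and derivatives. Subanalytic subsets of a line are finite unions of points and intervals. Every subanalytic set $X$ is a finite union of subanalytic $C^2$ manifolds, and $\dim(\overline X\setminus X)<\dim X$ if $X\ne\emptyset$.
- **(S2)** A positive subanalytic function of $\varepsilon>0$ is at least $c\varepsilon^A$ near $0$, for some $A$.
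- **(S3)** If $X\subset\mathbb R^d$ is bounded and subanalytic with $\dim X\le d-j$, its $\varepsilon$-neighborhood has measure at most $C\varepsilon^j$ for $\varepsilon\le1$.

From now on $\Omega$ is bounded, subanalytic, and equal to the interior of its closure. For $s<1$ the last condition is no restriction, because $\partial\Omega$ is a null set. It is needed only for Theorem 2.2.

### 2.2. Grids

Given $m\ge1$, split $\mathbb R$ into $J_{-1}=(-\infty,0]$, the intervals $J_k=[k,k+1]$ for $0\le k<m$, and $J_m=[m,\infty)$. Define a flow on $\mathbb R$ by

$$\varphi_\zeta(k+\tau)=k+\frac{\tau e^\zeta}{1-\tau+\tau e^\zeta}\quad(0\le k<m,\ 0\le\tau\le1),$$

and by $\varphi_\zeta(-\tau)=-\tau e^\zeta$, $\varphi_\zeta(m+\tau)=m+\tau e^\zeta$ for $\tau\ge0$. On each bounded interval this is the flow of $\tau(1-\tau)\partial_\tau$. The formulas extend to complex $|\zeta|<1/2$, with uniform Lipschitz bounds.

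A *grid* in $\mathbb R^d$ is a choice of $m_1,\dots,m_d$. It carries the action $\varphi_z(t)=(\varphi_{z_1}(t_1),\dots,\varphi_{z_d}(t_d))$. The orbits are the *faces* of the grid. The open faces are its *cells*, and the other faces form its *skeleton*. We put $\Box=\prod_i[0,m_i]$. On a bounded cell, $\tau\in(0,1)^d$ denotes the local coordinate, and

$$\varpi_i=\tau_i(1-\tau_i),\qquad \varpi^\beta=\prod_i\varpi_i^{\beta_i}.$$

### 2.3. Main results: weighted analytic regularity and exponential convergence

**Theorem 2.1.** *There are a grid and a locally Lipschitz subanalytic surjection $\Psi:\mathbb R^d\to\mathbb R^d$, depending only on $\Omega$, with the following properties.*

1. *There are finitely many bounded cells $Q$ that $\Psi$ maps by analytic diffeomorphisms onto disjoint open subsets of $\Omega$. These subsets, called patches, cover $\Omega$ up to a null set.*
2. *There are Lipschitz vector fields $V_1,\dots,V_d$ on $\mathbb R^d$ such that, on each patch, $V_i$ is the image of $\varpi_i\partial_{\tau_i}$ under $\Psi$.*
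3. *Let $0<s\le1$ and let $f$ satisfy (2.1). There is $\gamma=\gamma(\Omega,s,\rho_f)$ such that, for all $\beta\in\mathbb N_0^d$, the function $V^\beta u=V_1^{\beta_1}\cdots V_d^{\beta_d}u$ belongs to $\widetilde H^s(\Omega)$ and*

$$\|V^\beta u\|_{H^s(\mathbb R^d)}\le\gamma^{|\beta|+1}\beta!. \tag{2.2}$$

*Moreover, for each of the cells $Q$ in (1),*

$$\Big(\int_Q\big|\varpi^\beta\,\partial^\beta(u\circ\Psi)\big|^2\,|\det D\Psi|\Big)^{1/2}\le\gamma^{|\beta|+1}\beta!. \tag{2.3}$$

For $L\ge1$, subdivide every unit interval of the grid at the points with local coordinates $2^{-j}$ and $1-2^{-j}$, $1\le j\le L$. The products of the resulting closed intervals are the *elements* of a geometric mesh on $\Box$. Let $S^{L,p}$ be the space of Lipschitz functions $v$ on $\mathbb R^d$ that vanish outside $\Omega$ and for which $v\circ\Psi$ is, on each element, a polynomial of degree at most $p$ in each variable. These spaces lie in $\widetilde H^s(\Omega)$ and increase with $L$ and $p$.

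**Theorem 2.2.** *Let $0<s\le1$, let $f$ satisfy (2.1), and let $u_p\in S^{p,p}$ be the Galerkin approximation of $u$. Then $N=\dim S^{p,p}\le Cp^{2d}$ and*

$$\|u-u_p\|_{H^s(\mathbb R^d)}\le Ce^{-bp}\le C\exp\big(-b'N^{1/(2d)}\big).$$

*The positive constants depend only on $\Omega$, $s$ and $\rho_f$.*

**Remark 2.3.**

(i) A model patch is the cusp $\{0<x_1<1,\ 0<x_2<x_1^2\}$ with $\Psi(\tau)=(\tau_1,\tau_1^2\tau_2)$. There $V_1=(1-x_1)(x_1\partial_1+2x_2\partial_2)$ and $V_2=x_2(1-x_2/x_1^2)\partial_2$.

(ii) In polygons, the weights in [FMMS22] gain almost half a power of the distance to the boundary over what the energy norm gives. Theorem 2.1 does not track this gain.

(iii) The proof of Theorem 2.1 also applies to a bounded subanalytic right-hand side, which may jump across interfaces. For $s=1$ it also applies to a bounded, uniformly elliptic, subanalytic coefficient matrix. One adds these functions to the family $\mathcal F$ of Section 5, so that $\Psi$ then depends on them.

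## 3. Bands and holomorphic extension of subanalytic functions

### 3.1. Bands

For a unit vector $\lambda$, the graph of $\xi:\lambda^\perp\to\mathbb R$ in direction $\lambda$ is $\{w+\xi(w)\lambda\}$, and its subgraph is $\{w+y\lambda:y\le\xi(w)\}$. We need Valette's theorem on regular systems of hypersurfaces. It is proved in [Val05, Section 3] for semialgebraic sets. See [Val23] for o-minimal structures, which include the present case.

**Theorem 3.1 (Valette).** *Let $W\subset\mathbb R^d$ be subanalytic with empty interior. There are subanalytic sets $H_0,\dots,H_m$ whose union contains $W$, and unit vectors $\lambda_0,\dots,\lambda_{m-1}$, such that:*

1. *for $k<m$, the sets $H_k$ and $H_{k+1}$ are the graphs in direction $\lambda_k$ of Lipschitz functions $\xi_k\le\xi_k'$ on $\lambda_k^\perp$;*
2. *for $0<k<m$, the subgraph of $H_k$ is the same for $\lambda_{k-1}$ and $\lambda_k$.*

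The subgraphs form a chain $Y_0\subset\dots\subset Y_m$. The closed *bands*

$$G_{-1}=Y_0,\qquad G_k=Y_{k+1}\setminus\operatorname{int}Y_k\quad(0\le k<m),\qquad G_m=\mathbb R^d\setminus\operatorname{int}Y_m$$

cover $\mathbb R^d$. Their interiors are disjoint and meet no $H_j$.

Let $q_0:\mathbb R^{d-1}\to H_0$ be the graph parametrization. Define $g_k\ge0$ and $q_{k+1}$ recursively by

$$q_{k+1}=q_k+g_k\lambda_k\in H_{k+1}.$$

Projection along $\lambda_k$ is bi-Lipschitz on both $H_k$ and $H_{k+1}$. Hence each $q_k$ is a subanalytic bi-Lipschitz map onto $H_k$, and each $g_k$ is subanalytic and Lipschitz. Put $g_{-1}=g_m=1$ and

$$\Theta(x',t)=\begin{cases}q_0(x')+t\lambda_0,&t\in J_{-1},\\ q_k(x')+(t-k)\,g_k(x')\lambda_k,&t\in J_k,\ 0\le k<m,\\ q_m(x')+(t-m)\lambda_{m-1},&t\in J_m.\end{cases} \tag{3.1}$$

Then $\Theta$ maps $\mathbb R^{d-1}\times J_k$ onto $G_k$. The maps $(x',y)\mapsto q_k(x')+y\lambda_k$ are bi-Lipschitz and $g_k$ is Lipschitz. Therefore

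$$|\Theta(x',t)-\Theta(\bar x',\bar t)|\sim|x'-\bar x'|+g_k(x')\,|t-\bar t|\qquad(t,\bar t\in J_k). \tag{3.2}$$

In particular $\Theta$ is proper and locally Lipschitz. Since the interior of a band avoids $W$, we also have

$$\operatorname{dist}\big(q_k(x')+y\lambda_k,\,W\big)\ge c\min\{y,\,g_k(x')-y\}\qquad(0\le k<m,\ 0<y<g_k(x')). \tag{3.3}$$

In the two unbounded bands, the distance to $W$ is at least $c$ times the height below $H_0$ or above $H_m$.

**Lemma 3.2.** *Let $w:\mathbb R^{d-1}\times\mathbb R\to\mathbb C^n$ satisfy, for all $k$ and all $t,\bar t\in J_k$,*

$$|w(x',t)-w(\bar x',t)|\le M|x'-\bar x'|,\qquad|w(x',t)-w(x',\bar t)|\le Mg_k(x')|t-\bar t|.$$

*Then $w=v\circ\Theta$ for a unique function $v$, and $\operatorname{Lip}v\le CM$.*

*Proof.* By (3.2), $w$ defines a $CM$-Lipschitz function on each $G_k$. The functions on $G_{k-1}$ and $G_k$ agree on $H_k$. A point of $G_j\cap G_k$ with $j<k$ lies on all of $H_{j+1},\dots,H_k$, so these functions define a single function $v$. By (S1), every segment splits into finitely many segments, each contained in one band. Adding the estimates on the pieces gives the claim. ∎

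### 3.2. Preparation

The second tool is the subanalytic preparation theorem [Par94, LR97].

**Theorem 3.3 (Parusiński, Lion–Rolin).** *Let $F:\mathbb R^n\times\mathbb R\to\mathbb R$ be subanalytic. Then $\mathbb R^{n+1}$ is partitioned into finitely many subanalytic graphs and slabs $\{x'\in X,\ w_-(x')<y<w_+(x')\}$, where $w_\pm$ may be infinite, such that on each slab*

$$F(x',y)=a(x')\,|y-\theta(x')|^{r}\;U\Big(\big(b_j(x')|y-\theta(x')|^{r_j}\big)_{j=1}^N\Big). \tag{3.4}$$

*Here $a,\theta,b_j$ are subanalytic, the exponents are rational, and $y\ne\theta(x')$ on the slab. The argument of $U$ is bounded, and $U$ is analytic and nonzero near the closure of the range of this argument.*

Extend all these functions of $x'$ by zero outside their domains. Let $\mathcal W(F)$ consist of the zero function, the functions defining the graphs, the finite $w_\pm$, and the centers $\theta$. Let $\mathcal G(F)$ consist of $\mathcal W(F)$ and all the functions $a$, $b_j$, $1_X$. By compactness, there is $\varepsilon_0\in(0,1)$ with the following property.

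**(P)** At any point of a slab, multiply the numbers $a$, $b_j$, $|y-\theta|$ in (3.4) by complex factors within $\varepsilon_0$ of $1$. Then the right-hand side is holomorphic in these factors, and its modulus at most doubles.

**Lemma 3.4.** *Let $\eta:\mathbb R^d\to\mathbb R$ be subanalytic. There is a nonempty closed subanalytic set $W$ with empty interior such that, for every $x\notin W$, the function $\eta$ extends holomorphically to the complex ball of radius $c\operatorname{dist}(x,W)$ about $x$. The extension is bounded by $C|\eta(x)|$.*

*Proof.* Apply Theorem 3.3 $d$ times, with each coordinate in turn playing the role of $y$. Let $W$ be the closure of the union of the graphs of all functions in the resulting sets $\mathcal W$. By (P), for $x\notin W$ each function $\zeta\mapsto\eta(x+\zeta e_i)$ extends to $|\zeta|<\varepsilon_0\operatorname{dist}(x,W)$ with bound $2|\eta(x)|$.

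Fix $x\notin W$ and put $R=\varepsilon_0\operatorname{dist}(x,W)/(8d)$. Moving one coordinate at a time shows that $|\eta|\le2^d|\eta(x)|$ on $x+[-R,R]^d$. Rescale this cube to $[-1,1]^d$. For real values of the other variables, the rescaled function extends in each variable to the disc of radius $2$, with bound $M=2^{d+1}|\eta(x)|$. In particular it is continuous.

We finish with Bernstein's argument for separately analytic functions. The disc of radius $2$ contains the Bernstein ellipse with parameter $3$. Integrating first in the variable with the largest index, we find that the tensor Chebyshev coefficients satisfy

$$|c_\beta|\le2^dM\,3^{-\max_i\beta_i}\le2^dM\,3^{-|\beta|/d}.$$

The Chebyshev series therefore converges on a fixed complex neighborhood of the cube, with bound $CM$. ∎

## 4. Lipschitz deformations with a holomorphic parameter

**Theorem 4.1.** *Let $\mathcal F$ be a finite set of subanalytic functions $\mathbb R^d\to\mathbb R$. There are a grid, a proper, locally Lipschitz, subanalytic surjection $\Psi:\mathbb R^d\to\mathbb R^d$, and maps $\Phi_z:\mathbb R^d\to\mathbb R^d$ for $z\in\mathbb R^d$, such that*

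$$\Phi_z\circ\Psi=\Psi\circ\varphi_z \tag{4.1}$$

*and, for some $\rho,C>0$, the following hold.*

1. *For every $x$, the map $z\mapsto\Phi_z(x)$ extends to $P_\rho$. For every $z\in P_\rho$, the map $\Phi_z:\mathbb R^d\to\mathbb C^d$ satisfies $\operatorname{Lip}\Phi_z\le C$.*
2. *For every $\eta\in\mathcal F$ and every $x$, the function $z\mapsto\eta(\Phi_zx)$ extends to $P_\rho$. Its extension $\eta_z(x)$ satisfies $|\eta_z(x)|\le C|\eta(x)|$.*

We call a function with property (2) *tame*. We first record some consequences of the statement, because they enter the induction.

By (4.1), $(\Phi_z)$ is a group action, and its orbits are the images of the faces. Each $\Phi_z$ with real $z$ is bi-Lipschitz. By Cauchy's estimates, the Taylor series of $\Phi_z$ converges in the Lipschitz seminorm, so $z\mapsto D\Phi_z\in L^\infty$ is holomorphic. After reducing $\rho$,

$$\operatorname{Lip}(\Phi_z-\mathrm{id})\le C|z|,\qquad|\eta_z-\eta|\le C|z|\,|\eta|\qquad(z\in P_\rho). \tag{4.2}$$

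By the group property, a tame function has constant sign on each orbit, and

$$|\eta(\Phi_zx)|\le e^{C|z|}|\eta(x)|\qquad(z\in\mathbb R^d). \tag{4.3}$$

A set with a tame indicator function is thus a union of orbits.

**Lemma 4.2.** *Assume (4.1) and property (1). Let $\eta$ be Lipschitz and subanalytic. Suppose that $\eta$ and its partial derivatives, set to $0$ where they do not exist, are tame. Then $\operatorname{Lip}\eta_z\le C$ for all $z$ in a polydisc about $0$.*

*Proof.* For real $z$ the map $\Phi_z$ is bi-Lipschitz, so $\nabla\eta_z=(D\Phi_z)^\top(\nabla\eta)_z$ a.e. Both sides are holomorphic in $z$ as distributions in $x$. Hence the identity holds for complex $z$, and its right-hand side is uniformly bounded. By Vitali's theorem, the continuity of $\eta_z$ in $x$ also passes from real to complex $z$. ∎

*Proof of Theorem 4.1.* We use induction on $d$. The case $d=0$ is trivial.

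**Step 1.** (Choice of the bands and of the base.) Let $W$ be the union of the sets that Lemma 3.4 assigns to the members of $\mathcal F$. Apply Theorem 3.1 to $W$. A *half band* is one of the triples $(q,\lambda,g)$ in the list

$$(q_k,\lambda_k,g_k),\quad(q_{k+1},-\lambda_k,g_k)\quad(0\le k<m),\qquad(q_0,-\lambda_0,\infty),\quad(q_m,\lambda_{m-1},\infty).$$

Every point outside $\bigcup_kH_k$ equals $q(x')+y\lambda$ with $0<y\le g(x')/2$ for some half band. For each half band and each $\eta\in\mathcal F$, consider the subanalytic function

$$F(x',y)=\eta(q(x')+y\lambda).$$

Let $\mathcal F'$ be the finite family of functions on $\mathbb R^{d-1}$ consisting of:

- the $g_k$, the components of the $q_k$, and their first partial derivatives;
- the functions $\eta\circ q_k$ for $\eta\in\mathcal F$;
- the members of all the sets $\mathcal G(F)$.

The induction hypothesis for $\mathcal F'$ gives $\Psi'$ and $\Phi'_{z'}$. We take $m_d=m$ and define

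$$\Psi(t',t_d)=\Theta(\Psi'(t'),t_d).$$

This is a proper, locally Lipschitz, subanalytic surjection.

**Step 2.** (Construction of $\Phi_z$.) For small complex $z=(z',z_d)$ and $t\in J_k$ with $0\le k<m$, put

$$w_z(x',t)=(q_k)_{z'}(x')+\big(\varphi_{z_d}(t)-k\big)\,(g_k)_{z'}(x')\,\lambda_k.$$

On the unbounded intervals use the corresponding lines of (3.1). For real $z$ we have $w_z(x',t)=\Theta(\Phi'_{z'}x',\varphi_{z_d}t)$. By the identity theorem, the formulas agree at integer $t$ also for complex $z$.

By Lemma 4.2, $w_z$ is uniformly Lipschitz in $x'$. Since $|(g_k)_{z'}|\le Cg_k$, it also satisfies the second hypothesis of Lemma 3.2. Hence $w_z=\Phi_z\circ\Theta$ with $\operatorname{Lip}\Phi_z\le C$. This proves (1), and (4.1) for small real $z$. For other real $z$, set $\Phi_z=(\Phi_{z/n})^n$ with $n$ large.

**Step 3.** (Tameness at a generic height.) Let $\eta\in\mathcal F$. If $x=q_k(x')$, then $\eta(\Phi_zx)=(\eta\circ q_k)(\Phi'_{z'}x')$, and (2) holds by the choice of $\mathcal F'$.

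Now let $x=q(x')+y\lambda$ with $0<y\le g(x')/2$. For real $z$,

$$\eta(\Phi_zx)=F(\Phi'_{z'}x',y_z).$$

The ratio $y_z/y$ equals $e^{z_d}$ in the unbounded bands. In the bounded bands it equals

$$\frac{e^{z_d}}{1-\tau+\tau e^{z_d}}\cdot\frac{g_{z'}(x')}{g(x')}\qquad\text{or}\qquad\frac{1}{1-\tau+\tau e^{z_d}}\cdot\frac{g_{z'}(x')}{g(x')},$$

with some $\tau\in(0,1)$. Thus $y_z$ extends to a fixed polydisc, and

$$|y_z-y|\le C|z|\,y. \tag{4.4}$$

By (3.3) and Lemma 3.4, there is $c_0\in(0,1/4]$ with the following property.

**(H)** If $\bar x'$ is real and $0<\bar y\le\frac34g(\bar x')$, then $F(\bar x',\cdot)$ extends holomorphically to the disc of radius $c_0\bar y$ about $\bar y$, with bound $C|F(\bar x',\bar y)|$.

The set $\mathcal W(F)$ is finite. We can therefore choose $y_0\in[y,(1+c_0/4)y]$ such that

$$|y_0-w(x')|\ge\kappa y_0\qquad\text{for all }w\in\mathcal W(F),$$

where $\kappa>0$ does not depend on $x$. Then $|w(x')|\le(1+1/\kappa)|y_0-w(x')|$.

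By (4.2) in dimension $d-1$, there are $\rho_1>0$ and $\kappa_1\in(0,c_0)$, independent of $x$, such that for $z'\in P_{\rho_1}$ and $|\bar y-y_0|<\kappa_1y_0$,

$$\left|\frac{\bar y-w_{z'}(x')}{y_0-w(x')}-1\right|<\varepsilon_0\qquad\text{for all }w\in\mathcal W(F).$$

We may also assume that the functions $a$ and $b_j$ change by factors within $\varepsilon_0$ of $1$. For real $(z',\bar y)$ in this range, the point $(\Phi'_{z'}x',\bar y)$ stays in one slab, since the sets $X$ are invariant.

By (P), the function $F(\Phi'_{z'}x',\bar y)$ extends holomorphically to this range of $(z',\bar y)$. It is bounded there by $2|F(x',y_0)|$, which is at most $C|\eta(x)|$ by (H).

**Step 4.** (Propagation to the actual height.) Expand this extension as

$$\sum_{n\ge0}a_n(z')\Big(\frac{\bar y-y_0}{y_0}\Big)^n.$$

Step 3 gives $|a_n|\le C|\eta(x)|\,\kappa_1^{-n}$ on $P_{\rho_1}$. After reducing $\rho_1$, we have $y_0\le\frac34g(\Phi'_{z'}x')$ for real $z'\in P_{\rho_1}$. For these $z'$, property (H) gives the better bound $|a_n(z')|\le C|\eta(x)|\,c_0^{-n}$.

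For small complex $z'$, apply the two-constants theorem on a half disc in the complex line through $\operatorname{Re}z'$ with direction $\operatorname{Im}z'$. It yields

$$|a_n(z')|\le C|\eta(x)|\,c_0^{-n}\,(c_0/\kappa_1)^{Cn|z'|}\le C|\eta(x)|\Big(\frac3{2c_0}\Big)^n\qquad(z'\in P_{\rho_2}),$$

with $\rho_2$ independent of $x$ and $n$.

The series therefore converges for $z'\in P_{\rho_2}$ and $|\bar y-y_0|\le c_0y_0/2$, with bound $C|\eta(x)|$. By (H), it represents $F(\Phi'_{z'}x',\bar y)$ at real points of this range. By (4.4) we may substitute $\bar y=y_z$ for $z$ in a fixed polydisc. This proves (2). ∎

We also need the metric structure of $\Psi$. At level $i$, the induction produces a map $\Psi^{(i-1)}$ and band widths $g_k^{(i)}$ on $\mathbb R^{i-1}$. Put

$$\ell_{i,k}(t)=g_k^{(i)}\big(\Psi^{(i-1)}(t_1,\dots,t_{i-1})\big),\qquad\ell_i(t)=\ell_{i,k}(t)\quad\text{if }t_i\in\operatorname{int}J_k.$$

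The $\ell_{i,k}$ are nonnegative and locally Lipschitz, and (4.3) gives

$$\ell_{i,k}(\varphi_zt)\le e^{C|z|}\ell_{i,k}(t). \tag{4.5}$$

On each cell, $\ell_{i,k}$ is therefore positive or identically zero. We call a cell *regular* if all the $\ell_i$ are positive on it.

**Lemma 4.3.**

1. *On each cell, $\Psi$ is analytic and $|D\Psi\,\xi|\sim\sum_i\ell_i|\xi_i|$ for $\xi\in\mathbb R^d$.*
2. *$\Psi$ maps the regular cells diffeomorphically onto disjoint open sets, and $|\det D\Psi|\sim\prod_i\ell_i$ on them. The images of all other faces are null sets.*
3. *If $\hat v$ is locally Lipschitz and $|\partial_i\hat v|\le M\ell_i$ a.e. for all $i$, then $\hat v=v\circ\Psi$ with $\operatorname{Lip}v\le CM$.*

*Proof.* Analyticity follows from $\Psi(\varphi_zt)=\Phi_z(\Psi t)$. The estimate in (1) follows from (3.2) by induction.

For (2), note that $\Theta$ maps $\{g_k>0\}\times\operatorname{int}J_k$ bijectively onto the interior of $G_k$. It maps the rest of $\mathbb R^{d-1}\times J_k$ into $\bigcup_jH_j$, and it maps null sets to null sets. Now use induction and (1).

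For (3), the induction hypothesis gives $\hat v(\cdot,t_d)=w(\cdot,t_d)\circ\Psi'$ with $\operatorname{Lip}w(\cdot,t_d)\le CM$. This holds for a.e. $t_d$, and then for all $t_d$ by continuity. Likewise, the bound on $\partial_d\hat v$ gives the second hypothesis of Lemma 3.2 for all $x'$. That lemma completes the proof. ∎

## 5. Weighted estimates: proof of Theorem 2.1

Let $B$ be an open ball containing the $1$-neighborhood of $\Omega$. Let $r_1,r_2,r_3$ be the truncated distance functions of Lemma A.1, which depend only on $\Omega$. Apply Theorem 4.1 to

$$\mathcal F=\{1_\Omega,\,1_B,\,r_1,\,r_2,\,r_3\}.$$

Only $1_\Omega$ matters for Theorem 2.1. The other functions are used in Section 6.

**Step 1.** (Patches and vector fields.) The sets $\Psi^{-1}(\Omega)$ and $\Psi^{-1}(B)$ are bounded open unions of faces, so they lie in the interior of $\Box$. Lemma 4.3 gives assertion (1). The fields $V_i=\partial_{z_i}\Phi_z|_{z=0}$ are Lipschitz by Cauchy's estimates, and (4.1) gives assertion (2).

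**Step 2.** (The deformed problem.) For small complex $z$ let $\mathcal J_z=\det D\Phi_z$. If $s<1$, define $a_z$ by inserting the factor

$$k_z(x,y)=\mathcal J_z(x)\mathcal J_z(y)\left(\frac{\sum_j\big(\Phi_z^j(x)-\Phi_z^j(y)\big)^2}{|x-y|^2}\right)^{-(d+2s)/2}$$

into the integral that defines $a$. If $s=1$, put

$$a_z(w,v)=\int\mathcal J_z\,(D\Phi_z^{-\top}\nabla w)\cdot(D\Phi_z^{-\top}\nabla v).$$

By (4.2), these coefficients are holomorphic in $z$ with values in $L^\infty$, and they differ from their values at $z=0$ by $O(|z|)$. So $a_z$ defines a holomorphic family of operators $A_z$ from the complexification of $\widetilde H^s(\Omega)$ to its dual. By a Neumann series, $A_z$ is invertible on a polydisc, with uniformly bounded inverse.

On $\Omega$ we have $|\Phi_zx-x|\le C|z|$. By (2.1), the map $z\mapsto\mathcal J_z\,(f\circ\Phi_z)\in L^2(\Omega)$ is therefore holomorphic and bounded near $0$. Hence

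$$u_z:=A_z^{-1}\big(\mathcal J_z\,(f\circ\Phi_z)\big)$$

is holomorphic and bounded on some $P_\rho$, with values in $\widetilde H^s(\Omega)$.

For real $z$, the map $\Phi_z$ is bi-Lipschitz and preserves $\Omega$. Composition with it is thus an automorphism of $\widetilde H^s(\Omega)$. A change of variables in the weak formulation shows that $u_z=u\circ\Phi_z$.

**Step 3.** (The estimates.) In the coordinates $\log(\tau_i/(1-\tau_i))$ on a patch, $\Phi_z$ is translation by $z$. Hence $\partial_z^\beta u_z|_{z=0}=V^\beta u$ in the sense of distributions on the patch. In particular $u\circ\Psi$ is smooth on the cell. Cauchy's estimates for $u_z$ give (2.2).

For (2.3), note that $\varphi_z(\tau)_i=\tau_i+w_i\varpi_i$ when

$$z_i=z_i(w)=\log\frac{1+w_i(1-\tau_i)}{1-w_i\tau_i}.$$

This function is holomorphic and bounded by $1$ for $|w_i|\le1/4$. The chain rule gives

$$\varpi^\beta\partial^\beta(u\circ\Psi)=\sum_{\alpha\le\beta}\frac{(V^\alpha u)\circ\Psi}{\alpha!}\;\partial_w^\beta\big(z(w)^\alpha\big)\Big|_{w=0}.$$

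The last factor is at most $4^{|\beta|}\beta!$ in modulus. Taking $L^2$ norms on the patch and using (2.2) gives (2.3), with a larger $\gamma$. ∎

## 6. Exponential convergence of $hp$ approximations

Throughout this section $\delta=2^{-L}$, and $L$ is large. The main issue is conformity, since $\Psi$ may collapse faces at arbitrary algebraic rates.

### 6.1. A stable interpolation operator

Let $h$ be one of the functions $\ell_{i,k}$ or $r_j\circ\Psi$. On every element $E$,

$$\max_Eh\le C_0\big(\min_Eh+\delta\big). \tag{6.1}$$

To see this, consider the coordinates in which $E$ touches the skeleton. Move these coordinates of a point of $E$ to the inner endpoint of their interval. This changes $h$ by at most $C\delta$. Any two points obtained in this way are related by some $\varphi_z$ with $|z|\le C$, so (4.3) or (4.5) applies.

Put $\mu=2C_0\delta$. We next flatten all bands of width at most $\mu$.

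**Lemma 6.1.** *There is a Lipschitz map $\widetilde\Psi:\Box\to\mathbb R^d$ such that:*

1. *$|\widetilde\Psi-\Psi|\le C\mu$;*
2. *$|\partial_i\widetilde\Psi|\le C\ell_i$ a.e., and $\partial_i\widetilde\Psi=0$ a.e. on $\{\ell_i\le\mu\}$;*
3. *$\widetilde\Psi(t)=\Psi(t)$ if no $\ell_{i,k}(t)$ lies in $(0,C\mu)$.*

*Proof.* Suppose that $\widetilde\Psi'$ has been constructed in dimension $d-1$. Then $|g_k\circ\widetilde\Psi'-g_k\circ\Psi'|\le C_1\mu$. Let

$$T(y)=\min\{y,\,2(y-(1+C_1)\mu)_+\},\qquad\tilde g_k=T\circ g_k\circ\widetilde\Psi',$$

and, for $0\le k<m$ and $0\le\tau\le1$,

$$\widetilde\Psi(t',k+\tau)=q_0(\widetilde\Psi't')+\sum_{j<k}\tilde g_j(t')\lambda_j+\tau\,\tilde g_k(t')\lambda_k.$$

The function $T$ is $2$-Lipschitz, and $T(y)=y$ for $y=0$ and for $y\ge2(1+C_1)\mu$. Comparison with (3.1) gives (1) and (3).

For fixed $t_d$, the map $\widetilde\Psi$ is a uniformly Lipschitz function of $\widetilde\Psi'$. This gives (2) for $i<d$. Finally, $|\partial_d\widetilde\Psi|=\tilde g_k$ vanishes if $\ell_d\le\mu$, and is at most $\ell_d+C_1\mu\le C\ell_d$ otherwise. ∎

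Let $I_p$ denote elementwise tensor interpolation of degree $p$ at the Chebyshev–Lobatto points. It preserves continuity, and its norm on $L^\infty$ is at most $Cp^d$. If $\hat w$ does not depend on $t_i$ on an element, then neither does $I_p\hat w$. Subtracting such a function and using Markov's inequality gives

$$\|\partial_iI_p\hat w\|_{L^\infty(E)}\le Cp^{d+2}\|\partial_i\hat w\|_{L^\infty(E)}. \tag{6.2}$$

**Lemma 6.2.** *Let $w$ be Lipschitz and supported within distance $1/2$ of $\Omega$. There is a function $\mathcal I_pw$ on $\mathbb R^d$ whose pullback by $\Psi$ equals $I_p(w\circ\widetilde\Psi)$ on $\Box$ and $0$ elsewhere. It satisfies*

$$\operatorname{Lip}\mathcal I_pw\le Cp^{d+2}\operatorname{Lip}w.$$

*Proof.* The function $w\circ\widetilde\Psi$ vanishes on $\partial\Box$, because $\Psi(\partial\Box)$ does not meet $B$. So its interpolant extends continuously by zero.

Fix an element $E$ and an index $i$. If $\max_E\ell_i\le\mu$, the $i$th derivative of the interpolant vanishes on $E$, by Lemma 6.1 and (6.2). Otherwise (6.1) gives $\max_E\ell_i\le2C_0\min_E\ell_i$. The derivative is then at most $Cp^{d+2}(\operatorname{Lip}w)\,\ell_i$ on $E$. Lemma 4.3(3) now applies. ∎

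### 6.2. Proof of Theorem 2.2

The mesh has $O(L^d)$ elements, which gives the bound on $N$. By Céa's lemma, it suffices to construct a good approximation of $u$. We use the scales

$$\varepsilon_1=\delta^{\kappa},\qquad\varepsilon_2=\varepsilon_1^{1/a},\qquad\varepsilon_3=\varepsilon_2^{1/a},$$

where $a>1$ is fixed in Step 2 and $\kappa\in(0,1/4)$ in Step 3.

**Step 1.** (The approximation.) Let $\vartheta(y)=\min\{1,(2-y)_+\}$ and $\psi_j=\mathcal I_1\big(\vartheta(r_j/\varepsilon_j)\big)$ for $j=1,2,3$. By Lemma 6.2 and (6.1),

$$0\le\psi_j\le1,\qquad\operatorname{Lip}\psi_j\le C/\varepsilon_j,$$

$$\psi_j=1\text{ on }\{r_j\le c\varepsilon_j\},\qquad\psi_j=0\text{ on }\{r_j\ge C\varepsilon_j\}.$$

Put

$$\chi=\prod_{j=1}^3(1-\psi_j),\qquad v=u\,\big(1-\vartheta(r_1/\varepsilon_1^2)\big).$$

By Lemma A.1, $v$ is bounded and $\operatorname{Lip}v\le C\varepsilon_1^{-2}$.

The set $\Box\setminus\Psi^{-1}(\Omega)$ is a union of closed faces. The function $v\circ\widetilde\Psi$ vanishes on it, because $C\mu\le\varepsilon_1^2$. Hence $\mathcal I_pv$ vanishes outside $\Omega$, and $\chi\,\mathcal I_pv\in S^{L,p+3}$. Since $\chi u=\chi v$,

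$$u-\chi\,\mathcal I_pv=(1-\chi)u+\chi\,(v-\mathcal I_pv). \tag{6.3}$$

**Step 2.** (The cut-off error.) Write $1-\chi=\pi_1+\pi_2+\pi_3$ with

$$\pi_3=\psi_3,\qquad\pi_2=(1-\psi_3)\psi_2,\qquad\pi_1=(1-\psi_3)(1-\psi_2)\psi_1.$$

Then $0\le\pi_j\le1$ and $\operatorname{Lip}\pi_j\le C/\varepsilon_j$. By (S3), the set $T_j=\Omega\cap\{\pi_j\ne0\}$ has measure at most $C\varepsilon_j^j$. Let $M_j=\sup_{T_j}|u|$.

For $s<1$, testing the equation with $\pi_j^2u$ gives

$$a(\pi_ju,\pi_ju)=\int f\pi_j^2u+\frac{C(d,s)}2\iint\frac{u(x)u(y)(\pi_j(x)-\pi_j(y))^2}{|x-y|^{d+2s}}\,dx\,dy\le C\varepsilon_j^{\,j-2s}M_j.$$

Here we used that the integrand vanishes unless $x$ or $y$ lies in $T_j$. By Lemma A.1, $M_2,M_3\le C$ and $M_1\le C(\varepsilon_1/\varepsilon_2^A)^s$. The three energies are thus bounded by constant multiples of $\varepsilon_3^{3-2s}$, $\varepsilon_2^{2-2s}$ and $\varepsilon_1^{1-s}\varepsilon_2^{-As}$.

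For $s=1$, the same test gives

$$a(\pi_ju,\pi_ju)=\int f\pi_j^2u+\int u^2|\nabla\pi_j|^2\le C\varepsilon_j^{\,j}+C\varepsilon_j^{\,j-2}M_j^2.$$

Now $M_3\le C$, $M_2\le C(\varepsilon_2/\varepsilon_3^A)^\theta$ and $M_1\le C\varepsilon_1/\varepsilon_2^A$.

In both cases, for $a$ large enough, all three energies are bounded by positive powers of $\varepsilon_3$. So for every fixed $\kappa$,

$$\|(1-\chi)u\|_{H^s(\mathbb R^d)}\le Ce^{-bL}. \tag{6.4}$$

**Step 3.** (The interpolation error.) By (4.5), there is $A_1\ge1$ such that on each bounded cell every $\ell_{i,k}$ is either zero or at least $c\operatorname{dist}(\cdot,\text{skeleton})^{A_1}$. Put $\theta_0=1/(2A_1)$. Call an element *good* if its distance from the skeleton is at least $\delta^{\theta_0}$.

The elements that are not good have total measure $O(\delta^{\theta_0})$, and so do their images under $\Psi$. On these images, Lemma 6.2 bounds $v-\mathcal I_pv$ and its gradient by $Cp^{d+2}\varepsilon_1^{-2}$.

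Cells that are not regular have null images, and $v-\mathcal I_pv$ vanishes outside $\Omega$. It remains to consider a good element $E$ in a regular cell whose image meets $\Omega\cap\{\chi\ne0\}$.

On $E$, each $\ell_{i,k}$ is zero or at least $c\delta^{1/2}$. So $\widetilde\Psi=\Psi$ on $E$ by Lemma 6.1. By (6.1), $r_1\ge c\varepsilon_1$ on $\Psi(E)$, so $v=u$ there. The side lengths of $E$ are at least $\delta$ and are comparable to the weights $\varpi_i$ on $E$. Also $|\det D\Psi|\ge c\delta^d$ on $E$.

Rescale $E$ to the unit cube. By (2.3) and the Sobolev embedding, the derivatives of the rescaled function $u\circ\Psi$ are bounded by $C\delta^{-d}\gamma_1^{|\beta|}\beta!$ for some $\gamma_1$. The function therefore extends to a fixed complex neighborhood of the cube, with bound $C\delta^{-d}$. Its interpolation error in $W^{1,\infty}$ is then at most $C\delta^{-d}e^{-b_0p}$ for some $b_0>0$. Scaling back and using Lemma 4.3(1), we obtain

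$$\|v-\mathcal I_pv\|_{W^{1,\infty}(\Psi(E))}\le C\delta^{-d-2}e^{-b_0p}.$$

Since $\operatorname{Lip}\chi\le C/\varepsilon_1$, these bounds combine to

$$\|\chi(v-\mathcal I_pv)\|_{H^1(\mathbb R^d)}\le C\varepsilon_1^{-1}\Big(p^{d+2}\varepsilon_1^{-2}\delta^{\theta_0/2}+\delta^{-d-2}e^{-b_0p}\Big).$$

Choose $\kappa=\theta_0/12$ and $p=A_0L$ with a large integer $A_0$. The right-hand side is then at most $Ce^{-bL}$.

**Step 4.** (Conclusion.) By (6.3), (6.4) and Step 3, the space $S^{L,A_0L+3}$ approximates $u$ in $H^s(\mathbb R^d)$ with error at most $Ce^{-bL}$. Given a large $p$, take $L=\lfloor(p-3)/A_0\rfloor$. Then $S^{L,A_0L+3}\subset S^{p,p}$, and the theorem follows. Small $p$ are covered by enlarging $C$. ∎

**Remark 6.3.** The Lipschitz condition in the definition of $S^{L,p}$ can be replaced by explicit linear constraints on continuous piecewise polynomials $\hat v$ that vanish outside $\Psi^{-1}(\Omega)$. One requires $\partial_i\hat v=0$ on every element on which $\ell_i$, extended continuously to the element, has a zero. By Lemma 4.3(3), these constraints imply the Lipschitz condition. The approximation constructed above satisfies them, and the constrained spaces are again nested.

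## 7. Conclusions

Weighted analytic regularity and exponential convergence for (1.1) do not require a polyhedral structure, a Lipschitz boundary, or a description of the singular functions. Subanalyticity of the domain suffices, in every dimension and for every $0<s\le1$. The geometric information is contained in Theorem 4.1, which does not depend on the operator.

We have not estimated the number of patches or the constants in terms of the complexity of $\Omega$, and we have not addressed mesh generation or quadrature. For $s=1$ in polygons and polyhedra, the classical exponents $1/3$ and $1/5$ are better than $1/(2d)$, because no refinement toward the smooth part of the boundary is needed there. We do not know whether those exponents hold in all subanalytic domains.

## Appendix A. Decay at the boundary

**Lemma A.1.** *There are closed subanalytic sets $Z_1=\partial\Omega$ and $Z_2,Z_3\subset\partial\Omega$, depending only on $\Omega$, with $\dim Z_j\le d-j$ and the following property. Put $r_j=\min\{1,\operatorname{dist}(\cdot,Z_j)\}$, with $r_j=1$ if $Z_j=\emptyset$. There are $A\ge1$ and $\theta>0$ such that, in $\Omega$,*

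$$|u|\le C,\qquad|\nabla u|\le C/r_1,\qquad|u|\le C\big(r_1/r_2^A\big)^s.$$

*If $s=1$, then also $|u|\le C\big(r_1/r_3^A\big)^\theta$.*

*Proof.* The first bound follows by comparison with the torsion function of a large ball. The second is the scaled interior estimate; see [RS14, Section 2] for $s<1$.

Let $D\subset\mathbb R^n$ be bounded, subanalytic, and equal to the interior of its closure. Let $Z(D)$ be the set of boundary points near which $\partial D$ is not a $C^2$ hypersurface. By (S1), it is closed and subanalytic, of dimension at most $n-2$. Near any other boundary point, $D$ lies on exactly one side of $\partial D$. The radii of touching balls are therefore locally bounded below off $Z(D)$. By (S2), every $x_0\in\partial D$ is touched from inside and from outside by balls of radius

$$c\min\{1,\operatorname{dist}(x_0,Z(D))\}^A. \tag{A.1}$$

Take $Z_2=Z(\Omega)$. If an exterior ball of radius $\varrho\le1$ touches $\partial\Omega$ at $x_0$, the standard barrier gives $|u(x)|\le C(|x-x_0|/\varrho)^s$; see [RS14, Lemma 2.6] for $s<1$. Choose $x_0$ nearest to $x$. This proves the third bound when $r_1(x)\le r_2(x)/2$. Otherwise it follows from the first.

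For the last bound we may assume $d\ge2$, since for $d=1$ it follows from the third with $Z_2=Z_3=\emptyset$. Apply Theorem 3.1 to $W=\partial\Omega$, and let $D_k\subset\mathbb R^{d-1}$ be the interior of $q_k^{-1}(\partial\Omega)$. Near each of its points, $\partial\Omega$ separates two nonempty open sets and so has dimension $d-1$. Hence $\partial\Omega=\bigcup_kq_k(\overline{D_k})$. Put $Z_3=\bigcup_kq_k(Z(D_k))$.

Let $x_0=q_k(x')$ with $x'\in\overline{D_k}$, and let $\varrho\le\varrho_0:=c\,r_3(x_0)^A$. By (A.1) for $D_k$, the set $D_k\cap B_\varrho(x')$ contains a ball of radius $\varrho/4$. Thus $\partial\Omega\cap B_{C\varrho}(x_0)$ contains a Lipschitz graph over a ball of radius $c\varrho$. Its capacity relative to $B_{2C\varrho}(x_0)$ is at least $c\varrho^{d-2}$.

Subtract from $u$ the Newtonian potential of $f1_\Omega$, which is Lipschitz on bounded sets. Maz'ya's boundary estimate for harmonic functions [HKM93, Chapter 6] then gives $|u(x)|\le C(|x-x_0|/\varrho_0)^\theta$. We conclude as for the third bound. ∎

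## References

[Ang90] S. Angenent, Nonlinear analytic semiflows, *Proc. Roy. Soc. Edinburgh Sect. A* 115 (1990).

[BFMMS26] B. Bahr, M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, Exponential convergence of $hp$-FEM for the integral fractional Laplacian on cuboids, arXiv:2603.09449.

[BG88] I. Babuška, B. Guo, Regularity of the solution of elliptic problems with piecewise analytic data. Part I, *SIAM J. Math. Anal.* 19 (1988).

[BiN19] G. Binyamini, D. Novikov, Complex cellular structures, *Ann. of Math.* 190 (2019).

[BoN23] J. P. Borthagaray, R. H. Nochetto, Besov regularity for the Dirichlet integral fractional Laplacian in Lipschitz domains, *J. Funct. Anal.* 284 (2023).

[CDN12] M. Costabel, M. Dauge, S. Nicaise, Analytic regularity for linear elliptic systems in polygons and polyhedra, *Math. Models Methods Appl. Sci.* 22 (2012).

[DM96] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996).

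[FMMS22] M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, Weighted analytic regularity for the integral fractional Laplacian in polygons, *SIAM J. Math. Anal.* 54 (2022); arXiv:2112.08151.

[FMMS23a] M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, Exponential convergence of $hp$-FEM for the integral fractional Laplacian in polygons, *SIAM J. Numer. Anal.* 61 (2023).

[FMMS23b] M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, Weighted analytic regularity for the integral fractional Laplacian in polyhedra, arXiv:2307.11679.

[Gru15] G. Grubb, Fractional Laplacians on domains, a development of Hörmander's theory of $\mu$-transmission pseudodifferential operators, *Adv. Math.* 268 (2015).

[HKM93] J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford University Press, 1993.

[HS21] F. Henríquez, C. Schwab, Shape holomorphy of the Calderón projector for the Laplacian in $\mathbb R^2$, *Integral Equations Operator Theory* 93 (2021).

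[Hun86] W. Hunziker, Distortion analyticity and molecular resonance curves, *Ann. Inst. H. Poincaré Phys. Théor.* 45 (1986).

[LR97] J.-M. Lion, J.-P. Rolin, Théorème de préparation pour les fonctions logarithmico-exponentielles, *Ann. Inst. Fourier* 47 (1997).

[Mos85] T. Mostowski, Lipschitz equisingularity, *Dissertationes Math.* 243 (1985).

[Par94] A. Parusiński, Lipschitz stratification of subanalytic sets, *Ann. Sci. École Norm. Sup.* 27 (1994).

[PP17] A. Parusiński, L. Păunescu, Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity, *Adv. Math.* 309 (2017).

[RS14] X. Ros-Oton, J. Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary, *J. Math. Pures Appl.* 101 (2014).

[SS18] D. Schötzau, C. Schwab, Exponential convergence of $hp$-FEM for elliptic problems in polyhedra: mixed boundary conditions and anisotropic polynomial degrees, *Found. Comput. Math.* 18 (2018).

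[Val05] G. Valette, Lipschitz triangulations, *Illinois J. Math.* 49 (2005).

[Val23] G. Valette, Regular vectors and bi-Lipschitz trivial stratifications in o-minimal structures, in *Handbook of Geometry and Topology of Singularities IV*, Springer, 2023.

[YC04] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
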